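\documentclass[12pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\Om}{\Omega}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\n}{\nabla}
\newcommand{\p}{\partial}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Ann}{\operatorname{Ann}}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fn}{\mathfrak n}
\newcommand{\Pp}{\mathcal P}
\newcommand{\Ss}{\mathcal S}
\newcommand{\Vv}{\mathcal V}
\newcommand{\hA}{\widehat A}

\begin{document}
\title[Transversality for $G_2$-instantons]
{Transversality for $G_2$-instantons with arbitrary compact structure group}
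\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A $G_2$-instanton is a connection over a 7-manifold whose curvature is annihilated by the 4-form $\psi$ of a $G_2$-structure. The proposal of Donaldson, Thomas and Segal to count these connections presupposes that they are unobstructed when $\psi$ is closed and generic.

We prove this for compact 7-manifolds with finite fundamental group. For a generic $\psi$ in a given cohomology class, every $G_2$-instanton with any compact structure group is unobstructed, whether or not it is irreducible. For an arbitrary fundamental group, the same holds for instantons with semisimple structure group and full holonomy, and these form a smooth 1-manifold over a generic path. The proof turns an obstruction class into an instanton for a noncompact group and perturbs $\psi$ to high order.
\end{abstract}
\maketitle
\tableofcontents

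\section{Introduction}
A \emph{$G_2$-instanton} is a connection $A$ on a principal $G$-bundle $P$ over a 7-manifold $X$ with a $G_2$-structure such that
\[
F_A\wedge\psi=0,
\]
where $\psi\in\Om^4$ is the 4-form of the structure. We call $\psi$ itself a $G_2$-structure and $A$ a \emph{$\psi$-instanton}, and we say that $\psi$ is \emph{coclosed} if $d\psi=0$. Throughout, $X$ is compact, connected, oriented and without boundary. When $\psi$ is coclosed and $G$ is compact, both the infinitesimal deformations of $A$ and the obstructions are given by
\[
H^1(\#_A)=\{\,c\in\Om^1(\ad P)\mid \psi\wedge d_Ac=0\,\}\big/d_A\Om^0(\ad P).
\]
If this space vanishes, $A$ is called \emph{unobstructed}, and it is then an isolated point of the moduli space.

\subsection*{Background}
Donaldson and Thomas \cite{DT} proposed to obtain invariants by counting $G_2$-instantons. Donaldson and Segal \cite{DS} developed the proposal for coclosed structures satisfying an open condition called tameness. One has to keep $d\psi=0$, since the equation is otherwise overdetermined. For unitary groups, the signs needed for a count were constructed by Joyce and Upmeier \cite{JU}.

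A count also requires the instantons to be unobstructed for generic $\psi$. The model for such a statement is the generic metrics theorem of Freed and Uhlenbeck \cite{FU} for $\mathrm{SU}(2)$-instantons on 4-manifolds. Results of this type are known for associative submanifolds, see Gayet \cite{Ga}. Kawai and Yamamoto \cite[Theorem 1.1 (2)]{KY} proved one for deformed Donaldson--Thomas connections on line bundles, under additional hypotheses. Mu\~noz and Shahbazi \cite{MS} obtained regularity for $\mathrm{Spin}(7)$-instantons by perturbations that are not subject to a closedness condition.

For $G_2$-instantons the statement has been a working expectation, see \cite{DS,Jo} and the introduction of \cite{KY}. We know of no earlier proof, even for $G=\mathrm{SU}(2)$.

\subsection*{Motivation}
It is natural to try the method of \cite[Section 3.6]{KY}, which lets $\psi$ vary in its cohomology class. An integration by parts shows that an obstruction class $c$ which is orthogonal to all these variations satisfies
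\begin{equation}\label{eq:first}
\la F_A\wedge d_Ac\ra=0 .
\end{equation}
For line bundles, \cite{KY} solves this equation by pointwise linear algebra. That is impossible for nonabelian groups. Already for $\mathrm{SU}(2)$, \eqref{eq:first} imposes at most 35 conditions on the 42-dimensional space $\Lambda^2_{14}\otimes\mathfrak{su}(2)$, while gauge transformations account for at most three dimensions. Our aim is to extract the missing conditions from variations of higher order.

\subsection*{Main results and implications}
For a coclosed $G_2$-structure $\psi$, let $\Pp_\psi$ be the set of $G_2$-structures in $\psi+d\Om^3$, with the $C^\infty$ topology. It is a Baire space.

\begin{theorem}[Theorem \ref{thm:generic}]\label{main1}
There is a residual subset $\Pp_\psi^{\rm reg}\subset\Pp_\psi$ such that the following hold for every $\psi'\in\Pp^{\rm reg}_\psi$, every compact Lie group $G$ and every principal $G$-bundle $P\to X$.
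\begin{enumerate}
\item If $\pi_1(X)$ is finite, every $\psi'$-instanton on $P$ is unobstructed.
\item If $\g=\operatorname{Lie}G$ is semisimple, every $\psi'$-instanton on $P$ with holonomy algebra $\g$ is unobstructed. Here $\pi_1(X)$ is arbitrary.
\end{enumerate}
\end{theorem}

Part (1) applies to every compact manifold with holonomy $G_2$. Since tameness is open, it gives tamed structures, arbitrarily close to the torsion-free one, for which all moduli spaces are discrete and unobstructed. Reducible instantons are included, and are unobstructed also in the directions normal to the reduction. In this respect (1) resembles the super-rigidity of holomorphic curves \cite{We}.

Some hypothesis is necessary. If $A$ is flat, the twisted de Rham cohomology $H^1(X;\ad P)$ injects into $H^1(\#_A)$ for every $\psi$.

\begin{theorem}[Theorem \ref{thm:path}]\label{main2}
Let $G$ be compact, connected and semisimple. Any smooth path in $\Pp_\psi$ with endpoints in $\Pp^{\rm reg}_\psi$ has arbitrarily small perturbations with the same endpoints, over which the moduli spaces of instantons on $P$ with holonomy algebra $\g$ form a smooth 1-manifold with boundary.
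\end{theorem}

Neither theorem asserts compactness, which is a separate problem.

\subsection*{Ideas used in the proof}
We take from \cite{KY} the variation of $\psi$ by exact forms, which leads to \eqref{eq:first}. We then absorb a solution into a new geometric structure, so that its deformations are again governed by the canonical complex of Reyes Carri\'on \cite{RC}. In a similar step in \cite{KY} the $G_2$-structure is changed, and here we change the structure group. The pair $(A,c)$ is an instanton $\hA$ for $G\ltimes\g$. This group has an invariant quadratic form $B$ of split signature, and \eqref{eq:first} says that the Chern--Weil form $B(F_{\hA}\wedge F_{\hA})$ vanishes.

Suppose that obstructed instantons exist for a nonmeagre set of $\psi$. We show that some $\hA$ then follows every variation of $\psi$ to infinite order, with vanishing Chern--Weil form. We insert variations that oscillate rapidly in $m$ directions. The resulting identities are rational in the frequencies. Their highest poles, at complex null covectors, give
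\[
B(F_{\hA},\n_{i_1}\cdots\n_{i_k}F_{\hA})=0,\qquad k=m-2 .
\]
So the holonomy algebra of $\hA$ is isotropic, which forces $c$ to be exact.

Rapidly oscillating perturbations were used by Henry \cite{He} in genericity problems where first order transversality fails. Higher order linearization is a familiar tool in inverse problems, see \cite{KLU}. The computation of the poles is analogous to the factorization of tree amplitudes in physics.

\subsection*{Organization of this paper}
Section \ref{sec:complex} introduces the canonical complex and the enlarged structure group. Section \ref{sec:CW} contains the main computation. In Section \ref{sec:vary} we prove Theorems \ref{main1} and \ref{main2}. Appendix \ref{app:lift} gives a lemma of Sard type, Appendix \ref{app:G2} the algebra of null covectors, and Appendix \ref{app:UC} a unique continuation theorem. Appendix \ref{app:not} lists the notation.

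\section{The canonical complex and extended instantons}\label{sec:complex}
In this section we recall the deformation complex and encode its cocycles as instantons. We fix a coclosed $G_2$-structure $\psi$ with metric $g$ and use the conventions of Appendix \ref{app:G2}.

\subsection{The canonical complex}
Let $\n$ be a $\psi$-instanton on a real vector bundle $E$, not necessarily preserving a metric. The \emph{canonical complex} \cite{RC} is the elliptic complex
\begin{equation}\tag{$\#_\n$}
0\to\Om^0(E)\xrightarrow{d_\n}\Om^1(E)\xrightarrow{\psi\wedge d_\n}\Om^6(E)\xrightarrow{d_\n}\Om^7(E)\to0 .
\end{equation}
For a connection $A$ on a principal bundle we take $E$ to be the adjoint bundle and write $(\#_A)$. Put $d_\n^*=-*d_\n*$ on 1-forms, and define an operator on $\Om^0(E)\oplus\Om^1(E)$ by
\[
D_\n(f,\alpha)=\big(d_\n^*\alpha,\ d_\n f+*(\psi\wedge d_\n\alpha)\big).
\]
Its symbol is $\sigma(\eta)(f,\alpha)=(-g(\eta,\alpha),\,f\eta+\eta\times\alpha)$. By \eqref{eq:cross},
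\begin{equation}\label{eq:cliff}
\sigma(\eta)\sigma(\eta')+\sigma(\eta')\sigma(\eta)=-2g(\eta,\eta'),
\end{equation}
so $D_\n$ is elliptic. If $\n$ preserves a metric, then $D_\n$ is self-adjoint, its kernel consists of the harmonic representatives of $H^0(\#_\n)\oplus H^1(\#_\n)$, and the Hodge star gives
\begin{equation}\label{eq:dual}
H^2(\#_\n)\cong H^1(\#_\n).
\end{equation}

\subsection{Extended instantons}
Let $H$ be a compact Lie group, possibly finite, with a fixed invariant inner product on its Lie algebra $\h$. Let $W$ be an orthogonal representation of $H$, possibly zero. Define $\mu:\Lambda^2W\to\h$ by $\la\mu(w,w'),x\ra=\la xw,w'\ra$. On $\mathfrak k=\h\oplus W\oplus\h$, set
\begin{align*}
[(x,w,y),(x',w',y')]&=\big([x,x'],\ xw'-x'w,\ [x,y']-[x',y]+\mu(w,w')\big),\\
B\big((x,w,y),(x',w',y')\big)&=\la x,y'\ra+\la w,w'\ra+\la y,x'\ra .
\end{align*}
This is the double extension of Medina and Revoy \cite{MR}. It is the Lie algebra of $K=H\ltimes L$, where $L$ is the simply connected nilpotent group with Lie algebra $0\oplus W\oplus\h$. The form $B$ is $K$-invariant.

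Let $P$ be a principal $H$-bundle, let $W_P$ be the associated vector bundle, and set $Q=P\times_HK$. A connection on $Q$ is a triple $\hA=(A,a,c)$, where $A$ is a connection on $P$, $a\in\Om^1(W_P)$ and $c\in\Om^1(\ad P)$. Its curvature is
\[
F_{\hA}=\big(F_A,\ d_Aa,\ d_Ac+\tfrac12\mu(a\wedge a)\big).
\]
We call $\hA$ an \emph{extended $\psi$-instanton} of type $(H,W,P)$ if $F_{\hA}\wedge\psi=0$. For $W=0$, this is a $\psi$-instanton $A$ together with a cocycle $c$ of $(\#_A)$.

\begin{lemma}\label{lem:CS}
Set $\Theta(\hA)=\la a\wedge d_Aa\ra+2\la c\wedge F_A\ra\in\Om^3$. Then
\[
d\Theta(\hA)=B(F_{\hA}\wedge F_{\hA}).
\]
The derivative of $\Theta$ in a direction $\alpha\in\Om^1(\ad Q)$ is $2B(\alpha\wedge F_{\hA})$ plus an exact form.
\end{lemma}
\begin{proof}
The definition of $\mu$ gives $-\la a\wedge F_A\wedge a\ra=\la F_A\wedge\mu(a\wedge a)\ra$, which proves the first formula. For $\alpha=(\dot A,\dot a,\dot c)$ it gives $\la a\wedge\dot A\wedge a\ra=\la\dot A\wedge\mu(a\wedge a)\ra$. Modulo exact forms, $\la a\wedge d_A\dot a\ra\equiv\la\dot a\wedge d_Aa\ra$ and $\la c\wedge d_A\dot A\ra\equiv\la\dot A\wedge d_Ac\ra$. The second formula follows.
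\end{proof}

\section{Instantons with vanishing Chern--Weil form}\label{sec:CW}
In this section $K$ is any Lie group, $B$ is an invariant symmetric bilinear form on its Lie algebra, and $Q\to X$ is a principal $K$-bundle.

\begin{definition}
Let $A$ be a smooth connection on $Q$. In local coordinates, regard the components $F_{ab}$ of $F_A$ as sections of $\ad Q$. Let $V_x(A)\subset(\ad Q)_x$ be the span of the values at $x$ of all sections $\n_{i_1}\cdots\n_{i_k}F_{ab}$ with $k\ge0$. This is the infinitesimal holonomy algebra. We call $A$ \emph{isotropic} if $B$ vanishes on $V_x(A)\times V_x(A)$ for every $x$.
\end{definition}

Let $\Vv=d\Om^3$, and let $\Vv'$ be its closure in the Sobolev space $L^2_5$. Fix a smooth path $(\psi_s)_{0<s<1}$ of smooth closed 4-forms and a smooth function $\chi>0$ on $(0,1)$. For $p\in\Vv'$, set
\[
\psi_{s,p}=\psi_s+\chi(s)p .
\]
Theorem \ref{main1} only needs a constant path and $\chi=1$. The rest of the section proves the following.

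\begin{theorem}\label{thm:CW}
Let $p_0\in\Vv$. For $p$ near $p_0$ in $\Vv'$, let $s(p)\in(0,1)$ and an $L^2_5$ connection $A(p)$ on $Q$ depend smoothly on $p$, and put $\psi(p)=\psi_{s(p),p}$. Suppose that $A(p_0)$ is smooth, that $\psi(p_0)$ is a $G_2$-structure, and that
\[
F_{A(p)}\wedge\psi(p)\qquad\text{and}\qquad B(F_{A(p)}\wedge F_{A(p)})
\]
vanish to infinite order at $p=p_0$. Then $A(p_0)$ is isotropic.
\end{theorem}

After replacing $\psi_s$ by $\psi_{s,p_0}$, we have $p_0=0$. Write $A=A(0)$, $F=F_A$ and $\psi=\psi(0)$, and use the metric $g$ of $\psi$.

The image of the elliptic operator $d_A^*d_A$ has a finite-dimensional complement $\mathcal C$ consisting of smooth sections. By the implicit function theorem, we can apply gauge transformations $\exp\zeta(p)$, with $\zeta(p)\in L^2_6$ smooth in $p$ and $\zeta(0)=0$, to arrange that
\begin{equation}\label{eq:gauge}
d_A^*(A(p)-A)\in\mathcal C .
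\end{equation}
This preserves the hypotheses.

\subsection{Oscillating perturbations}
We complexify all bundles and extend all operations complex multilinearly. Fix a coordinate chart $U$, a point $x_0\in U$, and $\rho\in C^\infty_c(U)$ equal to 1 near $x_0$. Choose constant complex 3-forms $\gamma_1,\dots,\gamma_m$. Choose constant real covectors $\xi_1,\dots,\xi_m$ such that the sums $\xi_J=\sum_{j\in J}\xi_j$, for $J\subset\{1,\dots,m\}$, are pairwise distinct. Let $\lambda\ge1$ be a parameter and put $\tau=\sqrt{-1}\lambda$.

A family $u(\lambda)$ of smooth sections over $X$ is \emph{slow} if there is $N$ such that $\|u\|_{C^l}=O(\lambda^N)$ for every $l$. It is \emph{negligible} if this holds for every $N\in\mathbb Z$. An \emph{$I$-wave} is a sum
\[
u=\sum_{J\subset I}e^{\tau\xi_J\cdot x}u^{(J)}
\]
in which each $u^{(J)}$ is slow, and is supported in $\operatorname{supp}\rho$ if $J\neq\emptyset$. We call $u^{(I)}$ the \emph{top amplitude}.

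Differential operators preserve $I$-waves. If $I$ and $J$ are disjoint, a product of an $I$-wave and a $J$-wave is an $(I\cup J)$-wave, and the top amplitudes multiply.

\begin{lemma}\label{lem:wave}
\leavevmode
\begin{enumerate}
\item The top amplitude of an $I$-wave is unique up to a negligible family.
\item Let $I\ne\emptyset$. If $f=D_Au$ is an $I$-wave and $\|u\|_{L^2}$ is polynomially bounded in $\lambda$, then $u$ is an $I$-wave. For $\emptyset\ne J\subset I$, its amplitudes have the asymptotic expansions
\begin{equation}\label{eq:WKB}
u^{(J)}\sim\sum_{n\ge0}\tau^{-n-1}\big(-\sigma(\xi_J)^{-1}D_A\big)^n\sigma(\xi_J)^{-1}f^{(J)} .
\end{equation}
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Suppose that $u=0$ and $I\neq\emptyset$. After multiplying by a cutoff equal to 1 on $\operatorname{supp}\rho$, all amplitudes have compact support in $U$. Their Fourier transforms are $O(\lambda^N(1+|\theta|)^{-l})$ for every $l$. For $|\theta|\le\delta\lambda$ with $\delta$ small, the transform of $u^{(I)}$ at $\theta$ is a sum of values of the other transforms at points of norm at least $\delta\lambda$. Hence it is $O((\lambda+|\theta|)^{-l})$ for all $\theta$ and every $l$.

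(2) For $J\ne\emptyset$, define $u^{(J)}$ by Borel summation of \eqref{eq:WKB}. Then the family $(\tau\sigma(\xi_J)+D_A)u^{(J)}-f^{(J)}$ is negligible. Thus $u^{(\emptyset)}=u-\sum_{J\ne\emptyset}e^{\tau\xi_J\cdot x}u^{(J)}$ has polynomially bounded $L^2$ norm, and $D_Au^{(\emptyset)}$ is slow. By the elliptic estimates, $u^{(\emptyset)}$ is slow.
\end{proof}

We use the exact forms
\[
p_j=\frac{1}{\tau\chi(s(0))}\,d\big(\rho\,e^{\tau\xi_j\cdot x}\gamma_j\big).
\]
For $I\ne\emptyset$, let $\alpha_I$, $F_I$ and $\psi_I$ be the derivatives of order $|I|$ of $A(p)$, $F_{A(p)}$ and $\psi(p)$ at $p=0$, evaluated on $(p_j)_{j\in I}$. Put $F_\emptyset=F$ and $u_I=(0,\alpha_I)$.

\begin{lemma}\label{lem:rec}
For $I\neq\emptyset$, the families $u_I$ and $F_I$ are $I$-waves. Near $x_0$ their top amplitudes have expansions $\sum_{n\ge0}\tau^{-n-1}u_I^n$ and $\sum_{n\ge0}\tau^{-n}F_I^n$, which satisfy
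\begin{equation}\label{eq:rec}
\begin{aligned}
\sigma(\xi_I)u^n_I&=-\Big(0,\ *\sum_{j\in I}F^n_{I\setminus\{j\}}\wedge\xi_j\wedge\gamma_j+*(b_I^n\wedge\psi)\Big)-D_Au_I^{n-1},\\
F^n_I&=\xi_I\wedge\alpha_I^n+d_A\alpha_I^{n-1}+b_I^n,\\
b_I^n&=\frac12\sum_{\emptyset\ne J\subsetneq I}\ \sum_{i+l=n-2}[\alpha_J^i\wedge\alpha^l_{I\setminus J}].
\end{aligned}
\end{equation}
Here $\alpha^n_I$ is the 1-form part of $u^n_I$, $u_I^{-1}=0$, $F^0_\emptyset=F$, and $F^n_\emptyset=0$ for $n>0$. Moreover, for every $k\ge0$,
\begin{equation}\label{eq:id}
\sum_{J\subset I}\sum_{i=0}^kB\big(F^i_J\wedge F^{k-i}_{I\setminus J}\big)=0 .
\end{equation}
\end{lemma}
\begin{proof}
Derivatives at $p=0$ are bounded multilinear maps, so their values on the $p_j$ are polynomially bounded in $\lambda$. By \eqref{eq:gauge}, $d_A^*\alpha_I$ is slow. The form $\psi_I$ is a combination of fixed smooth forms and of the $p_j$, $j\in I$, with polynomially bounded scalar coefficients. It is therefore an $I$-wave. Its top amplitude is zero for $|I|\ge2$, and equals $\xi_j\wedge\gamma_j$ near $x_0$ for $I=\{j\}$.

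Put $b_I=\frac12\sum_{\emptyset\ne J\subsetneq I}[\alpha_J\wedge\alpha_{I\setminus J}]$, so that $F_I=d_A\alpha_I+b_I$. The Leibniz rule applied to $F_{A(p)}\wedge\psi(p)$ gives
\[
D_Au_I=\Big(d_A^*\alpha_I,\ -*\sum_{\emptyset\ne J\subset I}F_{I\setminus J}\wedge\psi_J-*(b_I\wedge\psi)\Big).
\]
The first assertion and \eqref{eq:rec} follow from Lemma \ref{lem:wave} (2) by induction on $|I|$. The Leibniz rule also gives $\sum_{J\subset I}B(F_J\wedge F_{I\setminus J})=0$. By Lemma \ref{lem:wave} (1), the coefficient of $\tau^{-k}$ in the top amplitude of this sum vanishes. This is \eqref{eq:id}.
\end{proof}

\subsection{Reduction to constant coefficients}
Let $\Ss_n$ be the module, over the germs of smooth functions at $x_0$, generated by the sections $\n_{i_1}\cdots\n_{i_l}F_{ab}$ with $l\le n$. Put $\Ss_{-1}=0$. We have
\begin{equation}\label{eq:filt}
\n_i\Ss_n\subset\Ss_{n+1},\qquad[\Ss_l,\Ss_n]\subset\Ss_{l+n+2}.
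\end{equation}
For $l=0$ the second inclusion follows from $[F_{ab},v]=\n_a\n_bv-\n_b\n_av$. The general case follows by induction from $[\n_iv,v']=\n_i[v,v']-[v,\n_iv']$. By \eqref{eq:rec} and \eqref{eq:filt}, the components of $u^n_I$, $F^n_I$ and $b^n_I$ lie in $\Ss_n$.

We prove by induction on $k\geq 0$ that, for every $x_0\in U$,
\begin{equation}\label{eq:ind}
B(\Ss_l,\Ss_n)=0\qquad\text{whenever }l+n\le k .
\end{equation}
This gives Theorem \ref{thm:CW}. Assume \eqref{eq:ind} for $k-1$, which is an empty condition when $k=0$. Differentiating it gives $B(\n_iv,v')=-B(v,\n_iv')$ for $v\in\Ss_l$ and $v'\in\Ss_{k-1-l}$. It therefore suffices to show that
\begin{equation}\label{eq:goal}
B(F_{ab},\n_{i_1}\cdots\n_{i_k}F_{cd})(x_0)=0 .
\end{equation}

Let $\mathfrak m$ be the ideal of germs vanishing at $x_0$, and define finite-dimensional spaces
\[
\fn_n=\Ss_n/(\Ss_{n-1}+\mathfrak m\Ss_n).
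\]
By \eqref{eq:filt}, there are induced maps $\n_i:\fn_n\to\fn_{n+1}$ and brackets $\fn_l\times\fn_n\to\fn_{l+n+2}$. By the induction hypothesis, the value of $B$ at $x_0$ induces pairings $\fn_l\times\fn_{k-l}\to\CC$.

From now on $u^n_I$, $F^n_I$ and $b^n_I$ denote their classes with components in $\fn_n$, and $F$ denotes its class in $\Lambda^2_{14}\otimes\fn_0$. Equations \eqref{eq:rec} and \eqref{eq:id}, the latter for our fixed $k$, hold for these classes. In them, $g$, $*$, $\psi$ and $\sigma$ are evaluated at $x_0$, and
\[
D_A=\sum_i\sigma(dx^i)\n_i,\qquad d_A=\sum_idx^i\wedge\n_i .
\]
The $\n_i$ act only on the factor $\fn_n$, so they commute with all operations on forms.

Put $q(\eta)=g(\eta,\eta)$. Since $\sigma(\eta)^{-1}=-\sigma(\eta)/q(\eta)$, the recursion \eqref{eq:rec} defines $u^n_I$ and $F^n_I$ as rational functions of $\xi_1,\dots,\xi_m$. Their denominators are products of the $q(\xi_J)$ with $J\ne\emptyset$. Identity \eqref{eq:id} holds on an open set of real frequencies. Hence it holds for all \emph{complex} frequencies at which these denominators are nonzero.

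\subsection{The highest pole}
Put $I_j=\{1,\dots,j\}$ and use the independent variables $\eta_j=\xi_{I_j}$, with $\eta_0=0$. Thus $\xi_j=\eta_j-\eta_{j-1}$. Let $\Sigma=\{q=0\}\subset\CC^7$ be the null cone. Write
\[
\n_\eta=\sum_ig(\eta,dx^i)\n_i,\qquad
R_j\beta=\eta_j\wedge\big(\eta_j\times*(\beta\wedge\xi_j\wedge\gamma_j)\big)\quad(\beta\in\Lambda^2).
\]

\begin{proposition}\label{prop:pole}
For all $\eta_1,\dots,\eta_m\in\Sigma$, all $\gamma_j$, and all $n_j\geq0$ with $n_1+\dots+n_m=k$,
\begin{equation}\label{eq:pole}
B\big(F\wedge R_m\cdots R_1\n_{\eta_m}^{n_m}\cdots\n_{\eta_1}^{n_1}F\big)=0 .
\end{equation}
\end{proposition}
\begin{proof}
If a nonempty set $J$ is not one of the $I_j$, then $\xi_J$ involves at least two of the $\eta_j$. So $q(\xi_J)$ does not vanish identically on the irreducible variety $\Sigma^m$. By continuity, we may assume that all these $q(\xi_J)$ and all $\eta_j$ are nonzero.

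Given $z_1,\dots,z_m\in\CC\setminus\{0\}$, choose holomorphic curves $\eta_j(\epsilon)$ with
\[
\eta_j(0)=\eta_j,\qquad q(\eta_j(\epsilon))=\epsilon/z_j .
\]
Along them, $\sigma(\xi_{I_j})^{-1}=-z_j\epsilon^{-1}\sigma(\eta_j(\epsilon))$, while $\sigma(\xi_I)^{-1}$ is bounded for every other $I\neq\emptyset$.

Let $\ell(I)$ be the largest $j\ge0$ with $I_j\subset I$. For $\emptyset\ne J\subsetneq I$, at most one of $J$ and $I\setminus J$ contains 1. Hence
\begin{equation}\label{eq:ell}
\ell(J)+\ell(I\setminus J)\le\ell(I),\quad\text{with strict inequality if $I$ is some $I_j$}.
\end{equation}
Also $\ell(I_j\setminus\{i\})=i-1$ for $i\le j$. Induction on $|I|$ and $n$ in \eqref{eq:rec} now gives
\begin{equation}\label{eq:order}
u_I^n,\ F^n_I=O(\epsilon^{-n-\ell(I)}).
\end{equation}
Indeed, the right hand side of the first equation in \eqref{eq:rec} is always $O(\epsilon^{-n-\ell(I)})$, and for $I=I_j$ it is $O(\epsilon^{-n-j+1})$. In the latter case only the terms containing $F^n_{I_{j-1}}$ and $u^{n-1}_{I_j}$ can attain this order.

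Let $\bar u^n_j$ and $\bar F^n_j$ be the limits of $\epsilon^{n+j}u^n_{I_j}$ and $\epsilon^{n+j}F^n_{I_j}$ as $\epsilon\to0$. We obtain
\[
\bar u^n_j=z_j\sigma(\eta_j)\Big(\big(0,*(\bar F^n_{j-1}\wedge\xi_j\wedge\gamma_j)\big)+D_A\bar u_j^{n-1}\Big),
\qquad\bar F^n_j=\eta_j\wedge\bar\alpha^n_j ,
\]
where $\bar\alpha^n_j$ is the 1-form part of $\bar u^n_j$. Since $\sigma(\eta_j)^2=0$, we have $\sigma(\eta_j)\bar u^{n}_j=0$ for all $n$. By \eqref{eq:cliff}, it follows that $\sigma(\eta_j)D_A\bar u^{n-1}_j=-2\n_{\eta_j}\bar u_j^{n-1}$. Therefore
\[
\bar F^n_j=z_j\big(R_j\bar F^n_{j-1}-2\n_{\eta_j}\bar F^{n-1}_j\big).
\]
Starting from $\bar F^0_0=F$ and $\bar F^n_0=0$ for $n>0$, we find
\[
\bar F^k_m=(-2)^k\sum_{n_1+\dots+n_m=k}z_1^{n_1+1}\cdots z_m^{n_m+1}\,R_m\cdots R_1\n_{\eta_m}^{n_m}\cdots\n^{n_1}_{\eta_1}F .
\]

Now multiply \eqref{eq:id}, with $I=I_m$, by $\epsilon^{k+m}$. By \eqref{eq:ell} and \eqref{eq:order}, only the terms $J=\emptyset$ and $J=I_m$ survive as $\epsilon\to0$. They give $2B(F\wedge\bar F^k_m)=0$. This is a polynomial identity in $z_1,\dots,z_m$, and its coefficients give \eqref{eq:pole}.
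\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:CW}]
It remains to prove \eqref{eq:goal}. Take $m=k+2$ and $(n_1,\dots,n_m)=(0,1,\dots,1,0)$, and set
\[
T=\n_{\eta_{m-1}}\cdots\n_{\eta_2}F\in\Lambda^2_{14}\otimes\fn_k .
\]
Appendix \ref{app:G2} associates a plane $N_\eta\subset\Lambda^2_{14}$ with each nonzero null covector $\eta$. Let $\beta'\in N_{\eta_1}$ and $\beta''\in N_{\eta_m}$. By Proposition \ref{prop:chain}, for $(\eta_j)$ in a dense subset of $\Sigma^m$ we can choose the $\gamma_j$ so that $R_m\cdots R_1\beta=g(\beta',\beta)\beta''$. Taking the wedge product of \eqref{eq:pole} with $\varphi=*\psi$ and using \eqref{eq:14}, we get
\[
B\big(g(\beta'',F),\,g(\beta',T)\big)=0 .
\]
By continuity this holds for all nonzero null $\eta_j$.

The form $T$ does not depend on $\eta_1$ or $\eta_m$, and the planes $N_\eta$ span $\Lambda^2_{14}$. So every component of $F$ is $B$-orthogonal to every component of $T$. Finally, $T$ is multilinear in $\eta_2,\dots,\eta_{m-1}$, and null covectors span $\CC^7$. This proves \eqref{eq:goal}.
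\end{proof}

\section{Varying the $G_2$-structure}\label{sec:vary}
In this section we show that extended instantons are isotropic for generic $G_2$-structures, and we deduce the main theorems.

\subsection{Generic isotropy}
We keep the notation $\psi_{s,p}$ of Section \ref{sec:CW}.

\begin{theorem}\label{thm:iso}
For every $p$ outside a meagre subset of $\Vv$, the following holds. Let $s\in(0,1)$ be such that $\psi_{s,p}$ is a $G_2$-structure, and let $\hA$ be a smooth extended $\psi_{s,p}$-instanton of any type with
\begin{equation}\label{eq:side}
\int_X\Theta(\hA)\wedge\p_s\psi_{s,p}=0 .
\end{equation}
Then $\hA$ is isotropic.
\end{theorem}
\begin{proof}
There are countably many types $(H,W,P)$ up to isomorphism, so we fix one. In this proof, adjoints are taken with respect to a fixed auxiliary metric on $X$.

We first fix the gauge. By the slice theorem and the Lindel\"of property, there is a countable set of smooth connections $A_0$ on $P$ such that every smooth connection is gauge equivalent to one satisfying $d^*_{A_0}(A-A_0)=0$ for some $A_0$ in the set. The gauge transformation $\exp(0,w,0)$ of $Q$ fixes $A$ and adds $d_Aw$ to $a$. The transformation $\exp(0,0,y)$ fixes $A$ and $a$ and adds $d_Ay$ to $c$. So we can also arrange that $d_A^*a=0$ and $d_A^*c=0$.

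These changes preserve isotropy. They also preserve \eqref{eq:side}. Indeed, gauge transformations of $P$ fix $\Theta$, and the others change it by an exact form, by Lemma \ref{lem:CS} and the Bianchi identity.

It thus suffices to fix $A_0$ and consider the map
\[
\Phi(p,s,\hA)=\Big(F_{\hA}\wedge\psi_{s,p},\ d^*_{A_0}(A-A_0),\ d_A^*a,\ d_A^*c,\ \int_X\Theta(\hA)\wedge\p_s\psi_{s,p}\Big).
\]
It is smooth for $p\in\Vv'$ and $\hA$ of class $L^2_5$, with values in $L^2_4\oplus\R$. Let $Z$ be the set of its zeros for which $p\in\Vv$, $\psi_{s,p}$ is a $G_2$-structure, and $\hA$ is smooth and not isotropic. We have to show that the projection of $Z$ to $\Vv$ is meagre.

For real $\eta\ne0$, the equation $\eta\wedge\alpha\wedge\psi_{s,p}=0$ forces $\alpha$ to be a multiple of $\eta$. So at points of $Z$ the linearization in $\hA$ is overdetermined elliptic. The derivative of $\Phi$ in $(s,\hA)$ therefore has closed range and finite-dimensional kernel.

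Suppose that the projection is not meagre. Lemma \ref{lem:lift} gives a smooth map $p\mapsto(s(p),\hA(p))$ through a point of $Z$, lying over some $p_0$, along which $\Phi$ vanishes to infinite order at $p_0$. Write $\psi(p)=\psi_{s(p),p}$ and $\Theta(p)=\Theta(\hA(p))$. The forms $d_Aa\wedge\psi(p)$ and $F_A\wedge\psi(p)$ vanish to infinite order at $p_0$. Hence so does
\[
S(p)=\int_X\Theta(p)\wedge\psi(p).
\]
Since $\psi(p)$ is closed, Lemma \ref{lem:CS} gives, for $v\in\Vv$,
\[
\p_vS=2\int_XB(\p_v\hA\wedge F_{\hA})\wedge\psi(p)+(\p_vs)\int_X\Theta\wedge\p_s\psi_{s,p}+\chi(s)\int_X\Theta\wedge v .
\]
The left hand side and the first two terms on the right vanish to infinite order at $p_0$. Thus so does $\int_X\Theta(p)\wedge d\gamma$, for every $\gamma\in\Om^3$. By Stokes' theorem, all Taylor coefficients of
\[
d\Theta(p)=B(F_{\hA(p)}\wedge F_{\hA(p)})
\]
at $p_0$ are zero. Theorem \ref{thm:CW} shows that $\hA(p_0)$ is isotropic, which contradicts the definition of $Z$.
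\end{proof}

\subsection{Isotropic extended instantons}
The next result converts isotropy into exactness.

\begin{proposition}\label{prop:exact}
Let $\psi$ be coclosed and let $\hA=(A,a,c)$ be an isotropic extended $\psi$-instanton of type $(H,W,P)$. Suppose that the holonomy algebra $\h_0\subset\h$ of $A$ is $H$-invariant, and put $\fs=[\h_0,\h_0]$.
\begin{enumerate}
\item If no nonzero vector of $W$ is annihilated by $\h_0$, then $a\in d_A\Om^0(W_P)$.
\item If $W=0$ and $c\in\Om^1(\fs_P)$, then $c\in d_A\Om^0(\fs_P)$.
\end{enumerate}
\end{proposition}
\begin{proof}
Choose a ball $U$ on which $\dim V_x(\hA)$ takes its maximum value. Over $U$ these spaces form a parallel subbundle $\widehat V\subset\ad Q$. Its image $V$ under the projection to the first summand $\ad P$ is a parallel subbundle of $(\h_0)_P$ containing the values of $F_A$.

We claim that $V=(\h_0)_P$ on $U$. The orthogonal projection $\Pi$ onto $V^\perp$ is parallel. By Proposition \ref{prop:UC} (2), it extends to a parallel endomorphism over the universal cover $\widetilde X$. The form $\Pi F_A\in\Om^2_{14}$ is $d_A$-closed and vanishes on an open set, so it is zero by Proposition \ref{prop:UC} (1). By the Ambrose--Singer theorem, $\Pi$ annihilates $(\h_0)_P$. This proves the claim.

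Put $(W',a')=(W,a)$ in case (1), and $(W',a')=(\fs,c)$ in case (2). Map $\ad Q$ to $\ad P\oplus W'_P$ by sending $(x,w,y)$ to $(x,w)$ in case (1), and to $(x,y_\fs)$ in case (2), where $y_\fs$ is the orthogonal projection to $\fs$. This map is parallel for the connection
\[
(x,w)\mapsto(d_Ax,\ d_Aw-x\cdot a')
\]
on the target. So the image $\Gamma$ of $\widehat V$ is a parallel subbundle.

Suppose that $(0,w,y)\in\widehat V$. Isotropy gives $|w|^2=0$. It then gives $\la x,y\ra=0$ for all $x\in V=(\h_0)_P$, so $y_\fs=0$. In both cases, therefore, $\Gamma$ is the graph of a bundle map $\kappa:(\h_0)_P\to W'_P$ over $U$. Since $\Gamma$ is parallel,
\[
(d_A\kappa)(x)=x\cdot a'\qquad\text{for }x\in(\h_0)_P .
\]
The $H$-equivariant map $W'\to\operatorname{Hom}(\h_0,W')$ given by $w\mapsto(x\mapsto xw)$ is injective. This is the hypothesis in case (1), and in case (2) it holds because $\fs$ is semisimple. Applying an equivariant left inverse to $\kappa$, we get a section $w$ of $W'_P$ over $U$ with $d_Aw=a'$.

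It remains to extend $w$. The connection $(w,t)\mapsto(d_Aw-ta',dt)$ on $W'_P\oplus\R$ is a $\psi$-instanton, and $(w,1)$ is parallel. By Proposition \ref{prop:UC} (2), the equation $d_Aw=a'$ has a solution on $\widetilde X$. Two solutions differ by a parallel section of $W'_P$, which is annihilated by $\h_0$ and hence is zero. So the solution is invariant under deck transformations and descends to $X$.
\end{proof}

\subsection{Vanishing of the obstruction}
Let $\Pp^{\rm reg}_\psi$ be the set of $\psi'\in\Pp_\psi$ for which every smooth extended $\psi'$-instanton is isotropic.

\begin{theorem}\label{thm:generic}
The set $\Pp^{\rm reg}_\psi$ is residual in $\Pp_\psi$. For $\psi'\in\Pp^{\rm reg}_\psi$ the following hold.
\begin{enumerate}
\item If $\pi_1(X)$ is finite, then $H^1(\#_\n)=0$ for every metric $\psi'$-instanton $\n$ on every Euclidean vector bundle $E$.
\item If $G$ is compact, $\g$ is semisimple, and $A$ is a $\psi'$-instanton on a $G$-bundle with holonomy algebra $\g$, then $H^1(\#_A)=0$.
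\end{enumerate}
\end{theorem}

Taking $E=\ad P$ in (1), we obtain Theorem \ref{main1}.

\begin{proof}
Apply Theorem \ref{thm:iso} with $\psi_s=\psi$ and $\chi=1$. Condition \eqref{eq:side} is then automatic, so $\Pp^{\rm reg}_\psi$ is residual.

For (2), let $c$ be a cocycle of $(\#_A)$. Then $(A,0,c)$ is an extended $\psi'$-instanton, so it is isotropic. By Proposition \ref{prop:exact} (2), $c$ is exact.

For (1), suppose first that $\n$ is flat. Its holonomy group $H$ is finite, and $E=W_P$ for an $H$-bundle $P$. Here $\mathfrak k=W$ and $B$ is positive definite. A cocycle $a$ is an extended instanton with curvature $d_\n a$, so isotropy gives $d_\n a=0$. Then $a$ has a primitive on $\widetilde X$, and averaging over the finite deck group gives a primitive on $X$.

In general, let $H$ be the closure of the holonomy group of $\n$. Then $E=W_P$, and $\n$ is induced by an instanton $A$ on an $H$-bundle $P$. The holonomy algebra $\h_0$ is invariant under the holonomy group, and hence under $H$.

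Write $\h=\fs\oplus\fs^\perp$ with $\fs=[\h_0,\h_0]$. The ideal $\h_0$ acts trivially on $\fs^\perp$, so $(\fs^\perp)_P$ is flat. The flat case and Proposition \ref{prop:exact} (2) show that $H^1(\#_A)=0$. By \eqref{eq:dual}, also $H^2(\#_A)=0$.

The vectors annihilated by $\h_0$ define a flat summand of $E$, which has already been treated. We may therefore assume that this summand is zero. Let $a\in\Om^1(W_P)$ satisfy $\psi'\wedge d_Aa=0$. Then
\[
d_A\big(\mu(a\wedge a)\wedge\psi'\big)=2\mu(d_Aa\wedge a)\wedge\psi'=0 .
\]
Since $H^2(\#_A)=0$, there is $c\in\Om^1(\ad P)$ with $\big(d_Ac+\frac12\mu(a\wedge a)\big)\wedge\psi'=0$. Thus $(A,a,c)$ is an extended $\psi'$-instanton. It is isotropic, and $a$ is exact by Proposition \ref{prop:exact} (1).
\end{proof}

\subsection{Paths of $G_2$-structures}
Finally, we prove Theorem \ref{main2} in the following form.

\begin{theorem}\label{thm:path}
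Let $G$ be compact, connected and semisimple, and let $P$ be a principal $G$-bundle. Let $(\psi_s)_{0\le s\le1}$ be a smooth path in $\Pp_\psi$ with endpoints in $\Pp^{\rm reg}_\psi$. For all $p$ in a residual subset of a neighborhood of $0\in\Vv$, the path $\psi'_s=\psi_s+s(1-s)p$ lies in $\Pp_\psi$, and
\[
\mathcal M=\{\,(s,[A])\mid F_A\wedge\psi'_s=0,\ A\text{ has holonomy algebra }\g\,\}
\]
is a smooth 1-manifold whose boundary is the part over $s=0,1$.
\end{theorem}
\begin{proof}
Take a small $p$ as in Theorem \ref{thm:iso}, with $\chi(s)=s(1-s)$. Let $(s_0,[A])\in\mathcal M$, and use the metric of $\psi'_{s_0}$. By the Ambrose--Singer theorem, connections near $A$ also have holonomy algebra $\g$. Their stabilizer is the center of $G$, which acts trivially on connections. Consider
\[
(s,f,\alpha)\mapsto\big(d_A^*\alpha,\ d_{A+\alpha}f+*(F_{A+\alpha}\wedge\psi'_s)\big).
\]
At a zero near $(s_0,0,0)$, apply $d^*_{A+\alpha}$ to the second component and use the Bianchi identity. This gives $d_{A+\alpha}f=0$, so $f=0$. By the slice theorem and elliptic regularity, the zero set is therefore a local model for $\mathcal M$.

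The derivative in $(f,\alpha)$ is the self-adjoint operator $D_A$, so the full derivative has index 1. Its cokernel consists of the harmonic cocycles $c$ with
\[
\int_X\la c\wedge F_A\ra\wedge\p_s\psi'_s\big|_{s=s_0}=0 .
\]
If $0<s_0<1$, this is condition \eqref{eq:side} for $(A,0,c)$. By Theorem \ref{thm:iso} and Proposition \ref{prop:exact} (2), $c$ is exact and hence zero. If $s_0$ is 0 or 1, then $D_A$ is invertible by Theorem \ref{thm:generic} (2). The implicit function theorem completes the proof.
\end{proof}

\appendix
\section{Formal solutions over nonmeagre sets}\label{app:lift}
This appendix contains our substitute for the Sard--Smale theorem. It has no surjectivity hypothesis.

Let $\Vv$ be a Fr\'echet space embedded continuously and densely in a separable Hilbert space $\Vv'$. Let $\mathcal X$ and $\mathcal Y$ be separable Hilbert spaces, and let $\Phi:\mathcal O\to\mathcal Y$ be a smooth map on an open set $\mathcal O\subset\Vv'\times\mathcal X$.

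\begin{lemma}\label{lem:lift}
Let $Z\subset\Phi^{-1}(0)\cap(\Vv\times\mathcal X)$ be any subset on which the partial derivative $\p_x\Phi$ has closed range and finite-dimensional kernel. Suppose that the projection of $Z$ to $\Vv$ is not meagre. Then there are $(p_0,x_0)\in Z$ and a smooth map $p\mapsto x(p)$, defined near $p_0$ in $\Vv'$, such that $x(p_0)=x_0$ and $\Phi(p,x(p))$ vanishes to infinite order at $p_0$.
\end{lemma}
\begin{proof}
Call a set \emph{small} if its projection to $\Vv'$ meets $\Vv$ in a meagre subset of $\Vv$. A \emph{chart of dimension $d$} is a smooth map $\kappa$ from an open subset of $\Vv'\times\R^d$ to $\mathcal X$ with $(p,\kappa(p,y))\in\mathcal O$. Put
\[
Z_\kappa=\{\,(p,y)\mid(p,\kappa(p,y))\in Z\,\}.
\]
Near a point of $Z$, compose $\Phi$ with the orthogonal projection onto the range of $\p_x\Phi$ at that point. By the implicit function theorem, the zero set of the composite is parametrized by a chart. Countably many such charts cover $Z$. So there is a chart $\kappa$ for which $Z_\kappa$ is not small. Choose one of minimal dimension $d$.

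Let $f$ be a smooth real function on the domain of $\kappa$ which vanishes on $Z_\kappa$ outside a small set. We claim that the same is true of $\p_vf$, for every $v\in\Vv$.

The set $\{f=0,\ \p_yf\ne0\}$ is covered by countably many graphs, on each of which one coordinate $y_i$ is a smooth function of $p$ and the other coordinates. Each graph gives a chart of dimension $d-1$. By minimality, this set meets $Z_\kappa$ in a small set.

The set $\{f=0,\ \p_yf=0,\ \p_vf\ne0\}$ is locally closed. It is thus a countable union of closed subsets $C$ of $\Vv'\times\R^d$ that are bounded in $y$. The projection of each $C$ is closed. On any line $p+\R v$, it consists of critical values of the function $t$ on the finite-dimensional manifold
\[
\{\,(t,y)\mid f(p+tv,y)=0,\ \p_vf(p+tv,y)\ne0\,\}.
\]
By Sard's theorem these values have measure zero. Hence the projection of $C$ meets $\Vv$ in a closed set with empty interior. This proves the claim.

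Apply the claim repeatedly to the components of $\Phi(p,\kappa(p,y))$ in an orthonormal basis of $\mathcal Y$, with $v$ ranging over a countable subset of $\Vv$ that is dense in $\Vv'$. Only countably many small sets are discarded. So there is $(p_0,y_0)\in Z_\kappa$ at which all derivatives of $\Phi(p,\kappa(p,y))$ in $p$ vanish. Take $x(p)=\kappa(p,y_0)$.
\end{proof}

\section{Null covectors in $G_2$-geometry}\label{app:G2}
This appendix fixes our conventions and computes the maps $R_j$. A $G_2$-structure is a 4-form which at each point, in some oriented coframe, equals $\psi=*\varphi$ with
\[
\varphi=e^{123}+e^{145}+e^{167}+e^{246}-e^{257}-e^{347}-e^{356}.
\]
Such coframes are orthonormal for the metric $g$. We complexify $\Lambda^k=\Lambda^k(\R^7)^*$ and extend $g$ bilinearly. The cross product $\eta\times\alpha=*(\psi\wedge\eta\wedge\alpha)$ satisfies
\begin{equation}\label{eq:cross}
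g(\eta,\eta\times\alpha)=0,\qquad\eta\times(\eta\times\alpha)=-g(\eta,\eta)\alpha+g(\eta,\alpha)\eta .
\end{equation}
The space $\Lambda^2_{14}=\{\beta\in\Lambda^2\mid\beta\wedge\psi=0\}$ is an irreducible $G_2$-module, and
\begin{equation}\label{eq:14}
*\beta=-\varphi\wedge\beta\qquad\text{for }\beta\in\Lambda^2_{14}.
\end{equation}
For a null covector $\eta\ne0$, set
\[
\Ann(\eta)=\{\,v\mid\eta\times v=0\,\},\qquad N_\eta=\eta\wedge\Ann(\eta)\subset\Lambda^2_{14}.
\]

\begin{lemma}\label{lem:null}
We have $\dim\Ann(\eta)=3$ and $\dim N_\eta=2$. There is a basis $\beta^1,\beta^2$ of $N_\eta$ such that, for all $\beta\in\Lambda^2$ and $\gamma\in\Lambda^3$,
\begin{equation}\label{eq:R}
\eta\wedge\big(\eta\times*(\beta\wedge\eta\wedge\gamma)\big)
=*(\beta^2\wedge\beta\wedge\gamma)\,\beta^1-*(\beta^1\wedge\beta\wedge\gamma)\,\beta^2 .
\end{equation}
The planes $N_\eta$ depend continuously on $\eta$ and span $\Lambda^2_{14}$.
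\end{lemma}
\begin{proof}
Put $f_j=e^{2j}+\sqrt{-1}e^{2j+1}$ for $j=1,2,3$. Since $G_2$ is transitive on orthonormal pairs, we may assume after rescaling that $\eta=f_1$. We have
\begin{gather*}
f_1\times f_1=f_1\times\bar f_2=f_1\times\bar f_3=0,\qquad f_1\times f_2=2\bar f_3,\qquad f_1\times f_3=-2\bar f_2,\\
f_1\times e^1=\sqrt{-1}f_1,\qquad f_1\times\bar f_1=-2\sqrt{-1}e^1 .
\end{gather*}
Thus $\Ann(f_1)=\operatorname{span}(f_1,\bar f_2,\bar f_3)$. Put $\beta^1=f_1\wedge\bar f_2$ and $\beta^2=f_1\wedge\bar f_3$. If $g(f_1,v)=0$, the table gives
\[
f_1\wedge(f_1\times v)=g(\bar f_2,v)\beta^2-g(\bar f_3,v)\beta^1 .
\]
For $v=*(\beta\wedge\eta\wedge\gamma)$ and any covector $u$, we have $g(u,v)=-*(\eta\wedge u\wedge\beta\wedge\gamma)$. In particular $g(\eta,v)=0$, and \eqref{eq:R} follows.

Continuity holds because the dimensions are constant. The span of the $N_\eta$ is a nonzero $G_2$-submodule of $\Lambda^2_{14}$, so it is the whole space.
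\end{proof}

\begin{proposition}\label{prop:chain}
Let $m\ge2$. The conditions
\begin{equation}\label{eq:trans}
\Ann(\eta_{j-1})\cap\Ann(\eta_j)=0\qquad(2\le j\le m)
\end{equation}
define a dense open subset of $\Sigma^m$. On this subset, for any $\beta'\in N_{\eta_1}$ and $\beta''\in N_{\eta_m}$ there are $\gamma_1,\dots,\gamma_m$ such that
\[
R_m\cdots R_1\beta=g(\beta',\beta)\beta''\qquad\text{for all }\beta\in\Lambda^2 .
\]
\end{proposition}
\begin{proof}
Condition \eqref{eq:trans} is Zariski open, and it holds for $(f_1,\bar f_1,f_1,\dots)$. This gives the first statement.

Let $j\ge2$. If $\beta\in N_{\eta_{j-1}}$, then $\beta\wedge\xi_j=\beta\wedge\eta_j$, so $R_j\beta$ is given by \eqref{eq:R} with $\eta=\eta_j$ and $\gamma=\gamma_j$. By \eqref{eq:trans}, the wedge product $N_{\eta_j}\otimes N_{\eta_{j-1}}\to\Lambda^4$ is injective. Hence the four matrix entries of $R_j:N_{\eta_{j-1}}\to N_{\eta_j}$ are independent linear functions of $\gamma_j$. It follows that every linear map $N_{\eta_1}\to N_{\eta_m}$ occurs as $R_m\cdots R_2$.

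Take $\gamma_1=\varphi$, and let $\beta^1,\beta^2$ be the basis of $N_{\eta_1}$ from Lemma \ref{lem:null}. Since $\xi_1=\eta_1$, equations \eqref{eq:14} and \eqref{eq:R} give
\[
R_1\beta=g(\beta^1,\beta)\beta^2-g(\beta^2,\beta)\beta^1 .
\]
If $\beta'=c_1\beta^1+c_2\beta^2$, choose $R_m\cdots R_2$ to send $\beta^2$ to $c_1\beta''$ and $\beta^1$ to $-c_2\beta''$.
\end{proof}

\section{Unique continuation}\label{app:UC}
A generic $G_2$-structure is not real analytic, and extended instantons need not preserve a positive definite metric. We therefore include a proof of the following. It combines the radial gauge argument of \cite[Section 4.3]{DK} with the Carleman estimate of \cite[Chapter 8]{BW}.

\begin{proposition}\label{prop:UC}
Let $\n$ be a smooth $\psi$-instanton on a vector bundle $E$ over the universal cover $\widetilde X$.
\begin{enumerate}
\item If $\beta\in\Om^2_{14}(E)$ satisfies $d_\n\beta=0$ and vanishes on a ball, then $\beta=0$.
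\item A parallel section $e$ of $E$ over a small ball extends to a parallel section over $\widetilde X$.
\end{enumerate}
\end{proposition}
\begin{proof}
Fix $R$ smaller than the injectivity radius. It suffices to pass from an arbitrarily small ball to the concentric ball of radius $R$. Then (1) follows along chains of balls. In (2), the sheaf of parallel sections is then locally constant, and hence constant on $\widetilde X$.

Trivialize $E$ by radial parallel transport and use polar coordinates with radius $t$. In case (1), put $\alpha=0$. In case (2), extend $e$ by radial parallel transport and put $\alpha=\n e$ and $\beta=d_\n\alpha=F_\n e$. Then
\[
\beta\in\Om^2_{14}(E),\qquad d_\n\beta=F_\n\wedge\alpha,\qquad i(\p_t)\alpha=0,\qquad\p_t\alpha=i(\p_t)\beta .
\]
In both cases $\alpha$ vanishes on every concentric ball on which $\beta$ vanishes.

Let $r>0$ be the radius of the largest such ball, and suppose that $r<R$. Replace $t$ by $t-r$. By \eqref{eq:14}, $|d_\n*\beta|\le C(|\beta|+|d_\n\beta|)$. For small $t\ge0$ we therefore have
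\begin{equation}\label{eq:UC}
|(d+d^*)\beta|\le C(|\beta|+|\alpha|),\qquad\|\alpha(t)\|^2\le C\int_0^t\|\beta\|^2 ,
\end{equation}
where $\|\cdot\|$ is the $L^2$ norm on $S^6$.

Up to an invertible factor and terms of order zero, the Dirac operator $d+d^*$ equals $\p_t+S_t$. Here $S_t$ is a smooth family of self-adjoint elliptic operators of first order on $S^6$. Let $v$ vanish at $t=0$ and $t=T$. Put $\phi=\lambda(T-t)^2$, $w=e^\phi v$ and $M=S_t-\phi'$. Integration by parts gives
\[
\int_0^Te^{2\phi}\|(\p_t+S_t)v\|^2=\int_0^T\big(\|w'\|^2+\|Mw\|^2+2\lambda\|w\|^2-\la S_t'w,w\ra\big).
\]
By ellipticity,
\[
|\la S'_tw,w\ra|\le C(\|S_tw\|+\|w\|)\|w\|\le\|Mw\|^2+C'(\lambda T+1)\|w\|^2 .
\]
So for $T$ small and $\lambda$ large, the integral is at least $\lambda\int_0^T\|w\|^2$.

Apply this to $\beta$ times a cutoff that equals 1 on $[0,T/2]$. Since $\phi$ is decreasing, \eqref{eq:UC} gives
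\[
(\lambda-C)\int_0^{T/2}e^{2\phi}\|\beta\|^2\le Ce^{2\phi(T/2)},
\]
with $C$ independent of $\lambda$. Letting $\lambda\to\infty$, we see that $\beta=0$ for $t\le T/2$. This contradicts the choice of $r$.
\end{proof}

\section{Notation}\label{app:not}
The following symbols occur in more than one section.

\begin{center}
\begin{tabular}{|l|l|}
\hline
Notation & Meaning\\ \hline\hline
$\Om^k(E)$ & Smooth $k$-forms with values in $E$\\
$W_P$ & The bundle associated with $P$ and a representation $W$\\
$\Vv$, $\Vv'$ & Exact smooth 4-forms, and their closure in $L^2_5$\\
$\psi_{s,p}$ & The closed 4-form $\psi_s+\chi(s)p$\\
$D_A$, $\sigma$ & The Dirac operator of $(\#_A)$, and its symbol\\
$\hA$, $\Theta(\hA)$ & A triple $(A,a,c)$, and its Chern--Simons form\\
$V_x(A)$ & The infinitesimal holonomy algebra at $x$\\
$\Sigma$, $N_\eta$ & The complex null cone, and the plane $\eta\wedge\Ann(\eta)$\\
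\hline
\end{tabular}
\end{center}

\end{document}
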